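# Laws and Engel conditions in left-orderable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every left-orderable $n$-Engel group is nilpotent, and that every left-orderable group satisfying a nontrivial law is locally indicable. We also prove that the bounded Engel elements of a left-orderable group with a law generate a locally nilpotent subgroup. The proofs combine a strengthening of the finite-generation method of Bastos, Shumyatsky, Tortora and Tota with a ping-pong argument for random homeomorphisms of the line.

## 1. Introduction

Write $x^y=y^{-1}xy$, $[x,y]=x^{-1}x^y$, $[x,{}_0y]=x$ and $[x,{}_{n+1}y]=[[x,{}_ny],y]$. An element $y$ of a group is *Engel* if for each $x$ there is an $n$ with $[x,{}_ny]=1$. If one $n$ works for all $x$, then $y$ is *$n$-Engel*, or *bounded Engel*. A group is $n$-Engel if all its elements are.

A *law* is an identity $v=1$, where $v$ is a nontrivial element of a free group. One may always take $v$ in two variables. A group is *left-orderable* if it has a left-invariant total order. It is *locally indicable* if each nontrivial finitely generated subgroup maps onto $\mathbb Z$.

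We answer two questions affirmatively.

1. *Is every left-orderable $n$-Engel group nilpotent?* This is Problem 2.25 of [2], and is equivalent to Rhemtulla's Problem 2.8 there.
2. *Is every left-orderable group with a law locally indicable?* See Navas [13, §1] and the comment on Problem 2.35 in [2].

**Previous results.** Kim and Rhemtulla [9] proved that bi-orderable $n$-Engel groups are nilpotent and that locally graded $n$-Engel groups are locally nilpotent. For left-orderable groups, Question 1 was settled only for $n\le4$, by Longobardi and Maj [10]; see also Havas and Vaughan-Lee [7].

Local indicability was known for left-orderable groups without free subsemigroups (Longobardi, Maj and Rhemtulla [11]) and for amenable ones (Witte Morris [17]). Navas [13, Theorem B] reduced Question 2 to groups all of whose actions on the line are of globally contracting type.

Bastos, Shumyatsky, Tortora and Tota [1] studied groups in which all values of a word $w$ are $n$-Engel. When $w$ is a power of a multilinear commutator, the verbal subgroup $w(G)$ is locally nilpotent if $G$ is residually finite [1], locally graded [15] or bi-orderable [16]. Non-commutator words in locally graded groups are also treated in [1].

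**New results.**

**Theorem A.** *Every left-orderable group satisfying a law is locally indicable.*

*More precisely, let $G\ne1$ be a finitely generated left-orderable group with finite abelianization. Let $\mu$ be a symmetric probability measure on $G$ with finite generating support. There is $c>0$ such that, for all large $m$, two independent elements with distribution $\mu^{*2m}$ satisfy no nontrivial relation of length at most $e^{cm^{1/3}}$, with probability at least $1-e^{-cm^{1/3}}$.*

**Theorem B.** *In a left-orderable group satisfying a law, the bounded Engel elements generate a locally nilpotent subgroup.*

**Corollary C.** *Let $G$ be left-orderable.*

1. *If $G$ is $n$-Engel, then $G$ is nilpotent, of class bounded in terms of $n$.*
2. *If $w$ is any word and all $w$-values in $G$ are $n$-Engel, then $w(G)$ is locally nilpotent.*

To our knowledge, Theorem B and Corollary C(2) are new even for bi-orderable groups. We do not settle Linnell's stronger question [2, Problem 2.35], in which "satisfies a law" is replaced by "has no nonabelian free subgroup".

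**Method.** We follow the strategy of [1, Theorem B]. Engel conditions make the terms of the derived series finitely generated. Lie methods force that series to stop. Finally, a hypothesis on finitely generated subgroups shows that the last term is trivial.

In [1], the first two steps use a commutator-closed generating set. Sections 2 and 3 remove that requirement in our setting. The third step in [1] uses the assumption that the group is locally graded. We replace it by Theorem A, proved in Sections 4–6.

## 2. Finite generation

Let $K^{\langle y\rangle}$ denote the subgroup generated by all $K^{y^j}$, $j\in\mathbb Z$. The starting point is the following fact from [1, §2].

**(F)** *If $K$ is finitely generated and $y$ is Engel, then $K^{\langle y\rangle}$ is finitely generated.*

Indeed, $\langle x\rangle^{\langle y\rangle}$ is generated by the finitely many nontrivial elements $[x,{}_iy]$.

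**Lemma 2.1.** *Let $M\le N$ be normal subgroups of a group $H$, with $N=\langle z\rangle M$ finitely generated. Suppose either that $z$ is Engel, or that $z=[g,y]$ with $g,y\in H$, $y$ Engel and $[z,y]\in M$. Then $M$ is finitely generated.*

*Proof.* We may assume that $N/M$ is infinite. Write $N=\langle z,F\rangle$ with $F\subset M$ finite. If $z$ is Engel, then $M=\langle F\rangle^{\langle z\rangle}$ and (F) applies.

In the second case put
$$K=\langle F,[z,y]\rangle^{\langle y\rangle},\qquad K_1=K^{\langle y^g\rangle}.$$
By (F), these are finitely generated subgroups of $M$. For $j\in\mathbb Z$ let $u_j=[g,y^j]=(y^g)^{-j}y^j$. Then $u_jKu_j^{-1}\le K_1$. Moreover,
$$u_{j+1}=u_jz^{y^j}=u_jz[z,y^j],\qquad [z,y^j]\in K.$$
Hence $u_j\in z^jM$, so the $u_j$ form a transversal of $M$ in $N$, with $u_0=1$. By Schreier's lemma, $M$ is generated by the elements
$$u_jfu_j^{-1}\quad(f\in F),\qquad u_jzu_{j+1}^{-1}=u_{j+1}[z,y^j]^{-1}u_{j+1}^{-1}.$$
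All of these lie in $K_1$, so $M=K_1$. ∎

**Proposition 2.2.** *If $H$ is generated by finitely many Engel elements, then all terms of its lower central series and of its derived series are finitely generated.*

*Proof.* Suppose that $\gamma_k(H)$ is finitely generated. The central factor $\gamma_k(H)/\gamma_{k+1}(H)$ is generated by the left-normed commutators $z_1,\dots,z_t$ of weight $k$ in the given generators. Each $z_i$ is Engel if $k=1$, and has the form $[g,y]$ with $y$ Engel if $k\geq2$. Apply Lemma 2.1 successively along the chain of normal subgroups $\langle z_i,\dots,z_t\rangle\gamma_{k+1}(H)$. This shows that $\gamma_{k+1}(H)$ is finitely generated.

By Gruenberg's theorem [14, 12.3.3], a soluble group generated by finitely many Engel elements is nilpotent. So $H^{(i)}\ge\gamma_k(H)$ for some $k$. The group $H^{(i)}/\gamma_k(H)$ is a subgroup of a finitely generated nilpotent group. Hence it is finitely generated, and so is $H^{(i)}$. ∎

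## 3. Nilpotent quotients

**Proposition 3.1.** *Let $H$ satisfy a law and be generated by finitely many bounded Engel elements. Then the nilpotent quotients of $H$ have bounded Hirsch length.*

The theorem of Zelmanov used in [1] requires all commutators in the generators to be ad-nilpotent. We know this only for the generators themselves. To compensate, we use that a group law yields a Lie identity which fails in $\mathfrak{sl}_2$, and adapt the argument of [19, §2].

All algebras in this section are over $\mathbb Q$. A *sandwich* of a Lie algebra $\mathfrak g$ is an element $a$ with $(\operatorname{ad}a)^2=0$. We use four results, all found in [19, §2].

* **(Z1)** (Kostrikin.) If $\mathfrak g$ has a nonzero ad-nilpotent element, then it has an element $b\ne0$ with $(\operatorname{ad}b)^3=0$.
* **(Z2)** (Fernández López, García and Gómez Lozano [6].) For such $b$, the space $\mathfrak g_b=\mathfrak g/\ker(\operatorname{ad}b)^2$ is a Jordan algebra under $\bar x\circ\bar y=\overline{[x,[b,y]]}$.
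* **(Z3)** (Zelmanov.) A nonzero Jordan algebra that is nil of bounded index has a nonzero absolute zero divisor. If $\mathfrak g_b$ has a nonzero absolute zero divisor, then $\mathfrak g$ has a nonzero sandwich.
* **(Z4)** (Grishkov.) A sandwich generates a locally nilpotent ideal.

**Lemma 3.2.** *Let $\mathfrak g$ be generated by finitely many ad-nilpotent elements. Suppose that it satisfies a multilinear identity $\varphi=0$ which fails in $\mathfrak{sl}_2(\mathbb Q)$. Then $\mathfrak g$ is nilpotent.*

*Proof.* Suppose not. Each term of the lower central series of $\mathfrak g$ is finitely generated as an ideal. By Zorn's lemma we may therefore pass to a non-nilpotent quotient all of whose proper quotients are nilpotent.

*Step 1: a two-generator bound.* Let $P$ be the Lie algebra with generators $e_0,e_1$ and relations
$$(\operatorname{ad}e_0)^3e_1=(\operatorname{ad}e_1)^3e_0=0.$$
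By the Gabber–Kac theorem, $P$ is the positive part of the affine algebra $A_1^{(1)}$. That is,
$$P\cong\mathbb Qe\oplus(\mathfrak{sl}_2\otimes t\mathbb Q[t]),$$
where $e$ is a root vector [8, Theorems 7.4 and 9.11].

The values of $\varphi$ on $\mathfrak{sl}_2$ span a nonzero ideal, hence all of $\mathfrak{sl}_2$. So the span of its values on $P$ contains $\mathfrak{sl}_2\otimes t^{\deg\varphi}\mathbb Q[t]$. The quotient of $P$ by this last ideal is nilpotent. Thus there is $q$ such that every quotient of $P$ satisfying $\varphi=0$ has class less than $q$.

*Step 2: $\mathfrak g$ has a nonzero sandwich.* Choose $b$ by (Z1). If $\mathfrak g_b=0$, then $b$ is a sandwich. Otherwise take $x\in\mathfrak g$ and work in $\mathfrak g\otimes\mathbb Q[t]/(t^{2q+1})$, which also satisfies $\varphi=0$.

The element $b'=\exp(t\operatorname{ad}x)b$ is the image of $b$ under an automorphism, so $(\operatorname{ad}b')^3=0$. By Step 1, the subalgebra generated by $b,b'$ has class less than $q$. The $q$th Jordan power of $\overline{b'}$ is represented by a commutator of length $2q-1$ in $b,b'$, and therefore vanishes.

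Since $(\operatorname{ad}b)^2$ kills $b$ and $[x,b]$, in $\mathfrak g_b\otimes\mathbb Q[t]/(t^{2q+1})$ we have
$$\overline{b'}=-\tfrac12t^2\bar x^2+O(t^3).$$
Taking the coefficient of $t^{2q}$ in its $q$th power gives $\bar x^{2q}=0$. As $x$ was arbitrary, (Z3) applies.

*Step 3: the contradiction.* By (Z4), $\mathfrak g$ has a locally nilpotent ideal $I\ne0$. The quotient $\mathfrak g/I$ is nilpotent, hence finite-dimensional. We show that $I$ is a finitely generated algebra.

The span of the ad-nilpotent elements of $\mathfrak g$ is invariant under $\exp(\alpha\operatorname{ad}a)$ for every generator $a$ and every $\alpha\in\mathbb Q$. It is therefore invariant under $\operatorname{ad}a$. Since it contains the generators, it equals $\mathfrak g$. Choose ad-nilpotent elements $b_1,\dots,b_s$ spanning a vector space complement $B$ to $I$. Choose a finite $F\subset I$ such that $B+\operatorname{span}F$ contains the generators of $\mathfrak g$ and all $[b_i,b_j]$.

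Call $\operatorname{ad}b_{i_1}\cdots\operatorname{ad}b_{i_k}(f)$, with $f\in F$ and $k\geq 0$, a *monomial* of length $k$. Call it *ordered* if $i_1\le\dots\le i_k$. Only finitely many ordered monomials are nonzero. Let $I_0\le I$ be the subalgebra they generate.

By the Leibniz rule, interchanging two adjacent operators changes a monomial by a linear combination of shorter monomials and brackets of shorter monomials. By induction on length, all monomials lie in $I_0$. Thus $[B,I_0]\subset I_0$, and $B+I_0$ is a subalgebra containing the generators. Hence $I_0=I$.

It follows that $I$ is nilpotent and finite-dimensional. So $\mathfrak g$ is finite-dimensional, soluble and spanned by ad-nilpotent elements. By Lie's theorem, $\operatorname{ad}\mathfrak g$ is strictly triangular over $\mathbb C$. Thus $\mathfrak g$ is nilpotent, a contradiction. ∎

*Proof of Proposition 3.1.* Let $v(x,y)=1$ be a law of $H$, and let $y_1,\dots,y_d$ be $n$-Engel generators. Expand
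$$\log v(e^X,e^Y)=\sum_jv_j(X,Y)$$
into homogeneous Lie polynomials. If every $v_j$ vanished on $\mathfrak{sl}_2(\mathbb Q)$, then $v$ would be trivial near the identity of $\mathrm{SL}_2(\mathbb R)^2$, and hence everywhere by analyticity. This is impossible because $\mathrm{SL}_2(\mathbb R)$ has a nonabelian free subgroup. So some $v_j$ is not an identity of $\mathfrak{sl}_2(\mathbb Q)$. By linearization, $v_j=0$ has a multilinear consequence $\varphi=0$ that fails in $\mathfrak{sl}_2(\mathbb Q)$.

Let $N$ be a torsion-free nilpotent quotient of $H$, with rational Malcev Lie algebra $\mathfrak n$. This algebra is generated by the elements $a_i=\log y_i$. Word maps are polynomial and $\log N$ is Zariski dense in $\mathfrak n$. So the identities $v=1$ and $[x,{}_ny_i]=1$ hold throughout $\exp\mathfrak n$.

Substituting $e^{tX},e^{tY}$ in the first identity shows that $\mathfrak n$ satisfies $v_j=0$, hence $\varphi=0$. Substituting $x=e^{tX}$ in the second and taking the term linear in $t$ gives $(e^{-\operatorname{ad}a_i}-1)^n=0$. Since $\operatorname{ad}a_i$ is nilpotent, this gives $(\operatorname{ad}a_i)^n=0$.

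Thus $\mathfrak n$ is a quotient of the universal Lie algebra on $a_1,\dots,a_d$ subject to $\varphi=0$ and $(\operatorname{ad}a_i)^n=0$. That algebra is finite-dimensional by Lemma 3.2, and its dimension bounds the Hirsch length of $N$. Finally, factoring out the torsion subgroup of a finitely generated nilpotent group does not change its Hirsch length. ∎

## 4. Harmonic actions

Throughout Sections 4–6, $G$ and $\mu$ are as in the second part of Theorem A. Put $S=\operatorname{supp}\mu$ and $\Lambda=\max_{s\in S}1/\mu(s)$. Actions are by increasing homeomorphisms of $\mathbb R$ and need not be faithful. We write $|E|$ for Lebesgue measure and $B(x,r)=[x-r,x+r]$.

An action is *harmonic* if it has no global fixed point and $\sum_s\mu(s)s(x)=x$ for all $x$. In that case Lebesgue measure is stationary:
$$\sum_s\mu(s)|sE|=|E|. \tag{1}$$
This is immediate for intervals, and follows for all Borel sets.

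We use the following results of Deroin, Kleptsyn, Navas and Parwani [5, Proposition 6.1, Lemma 6.4 and §8]. An action of a finitely generated group with no global fixed point and no closed discrete orbit has a unique minimal nonempty closed invariant set. This set supports every $\mu$-stationary Radon measure. Furthermore, every minimal action is conjugate to a harmonic one.

**Lemma 4.1.** *$G$ has a harmonic action, and every harmonic action of $G$ is minimal.*

*Proof.* In an action without global fixed points, a closed discrete orbit is order-isomorphic to $\mathbb Z$ and gives a surjection $G\to\mathbb Z$. So there is no such orbit.

A countable left-orderable group acts faithfully on the line. Restrict to a component of the complement of the fixed set, and collapse the gaps of the minimal set. This gives a minimal action, and hence a harmonic one. In any harmonic action, (1) shows that the minimal set supports Lebesgue measure, so it is all of $\mathbb R$. ∎

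Fix a harmonic action. The next estimates come from [5, §8]; we include the short proof.

**Lemma 4.2.** *Each $s\in S$ is $\Lambda$-bi-Lipschitz. There are $R,\sigma>0$ such that, for all $x$,*
$$\max_{s\in S}|s(x)-x|\le R,\qquad\sum_s\mu(s)(s(x)-x)^2\ge\sigma^2.$$

*Proof.* The first assertion follows from (1) and $S=S^{-1}$. Put
$$A_s(x)=\int_x^{s(x)}(x-s^{-1}(t))\,dt.$$
Then
$$\frac{(s(x)-x)^2}{2\Lambda}\le A_s(x)\le\frac{\Lambda(s(x)-x)^2}{2}.$$
The function $A_s$ is locally Lipschitz, with derivative $s(x)+s^{-1}(x)-2x$ almost everywhere. So $\sum_s\mu(s)A_s$ is constant. The constant is positive because there is no global fixed point. Both bounds follow. ∎

We next use compactness of the translates of an action, an idea due to Deroin [4]. Given real numbers $x_j$, consider the conjugate actions $t\mapsto g(t+x_j)-x_j$. By Lemma 4.2 and the Arzelà–Ascoli theorem, a subsequence converges locally uniformly to an action of $G$. The limit is harmonic: the mean-value identity passes to the limit, and the lower bound $\sigma^2$ excludes global fixed points.

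**Lemma 4.3.**

*(a) There are $L,\kappa>0$ such that every closed interval of length $L$ contains a closed interval $I$ with $|sI|\le|I|-\kappa$ for some $s\in S$.*

*(b) For each $\varepsilon>0$ there is $\ell$ such that, whenever $|x-y|\le R$, some $g\in G$ of $S$-length at most $\ell$ satisfies $|g(x)-y|<\varepsilon$.*

*Proof.* (a) Otherwise there are $x_j$ such that $|sI|>|I|-1/j$ for all $s\in S$ and all intervals $I\subset B(x_j,j)$. In a limit action, $|sI|\ge|I|$ for all $s$ and $I$. Since $S=S^{-1}$, this is an action by translations. It gives a nontrivial homomorphism $G\to\mathbb R$, contrary to hypothesis.

(b) Otherwise take pairs $(x_j,y_j)$ for which $\ell=j$ fails. Pass to a subsequence along which $y_j-x_j\to y$ and the conjugate actions converge. In the limit, $|g(0)-y|\ge\varepsilon$ for every $g\in G$. This contradicts Lemma 4.1. ∎

The rising-sun argument turns (a) into contraction at all small scales on a set of positive density.

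**Lemma 4.4.** *There are $r_0\in(0,L)$, $\lambda\in(0,1)$ and a closed set $Z\subset\mathbb R$ with the following properties. The set $Z$ meets every interval of length $L$ in measure at least $r_0$. If an interval $I$ has left endpoint in $Z$ and $|I|\le r_0$, then*
$$\sum_s\mu(s)|sI|^{1/2}\le\lambda|I|^{1/2}. \tag{2}$$
*For every bounded interval, (2) holds with $1$ in place of $\lambda$.*

*Proof.* Note that $\kappa<L$. Put $\beta=\kappa/(2L)$ and $r_0=\kappa/(4\Lambda)$. Let $Z$ be the closed set of points $z$ for which some $s\in S$ satisfies
$$s(z+t)-s(z)\le(1-\beta)t\quad\text{for all }t\in[0,r_0].$$

Take $I=[a,b]$ and $s$ as in Lemma 4.3(a). The function $\psi(t)=(1-\beta)t-s(t)$ is $\Lambda$-Lipschitz, and $\psi(b)-\psi(a)\ge\kappa/2$. For $u\in[\psi(a),\psi(a)+\kappa/4]$, let $z$ be the last point of $[a,b]$ at which $\psi=u$. Then $\psi\ge u$ on $[z,b]$, and $\Lambda(b-z)\ge\kappa/4$. Hence $z\in Z$. So $\psi(Z\cap[a,b])$ contains an interval of length $\kappa/4$, which gives $|Z\cap[a,b]|\ge r_0$.

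For any nondegenerate bounded interval $I$, put $u_s=|sI|/|I|$. By (1),
$$\sum_s\mu(s)\sqrt{u_s}=1-\tfrac12\sum_s\mu(s)(1-\sqrt{u_s})^2.$$
The remaining claims follow, with $\lambda=1-(1-\sqrt{1-\beta})^2/(2\Lambda)$. ∎

## 5. Contraction with high probability

Let $g_1,g_2,\dots$ be independent with distribution $\mu$. Put
$$X_{k,j}=g_j\cdots g_{k+1},\qquad X_j=X_{0,j}.$$
For each point $x$ and bounded interval $I$, the sequences $X_j(x)$ and $|X_jI|$ are martingales. By (1) and symmetry, every Borel set $E$ satisfies
$$\mathbb E|X_{k,j}E|=\mathbb E|X_{k,j}^{-1}E|=|E|. \tag{3}$$

Malicet [12] proved local exponential contraction for random walks on the circle. We need a statement of this kind on the line, with a failure probability that is small uniformly in the starting point.

**Lemma 5.1.** *There are $\theta,\rho,h>0$ and $n_0$ with the following property. For every $n\ge n_0$ and every $x$, some $y\in B(x,2Rn)$ satisfies*
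$$\mathbb P\big(|X_n[y,y+\rho]|\le e^{-hn}\big)\ge\theta/4.$$

*Proof.* Put $\theta=r_0/(4L)$, $\rho=\theta r_0/8$ and $h=\frac\theta2\log\frac1\lambda$. Assume $Rn\ge L$, and let $W=B(x,2Rn)$ and $W'=B(x,Rn)$. For $k<n$ we always have $X_k^{-1}W'\subset W$. So (3) gives
$$\int_W\mathbb P(X_k(y)\in Z)\,dy\ \ge\ |Z\cap W'|\ \ge\ r_0Rn/L\ =\ \theta|W|.$$
Hence there is $y\in W$ for which $V=\#\{0\le k<n:X_k(y)\in Z\}$ has mean at least $\theta n$. Since $V\le n$,
$$\mathbb P(V\ge\theta n/2)\ge\theta/2.$$

Let $I_k=X_k[y,y+\rho]$. The maximal inequality for nonnegative martingales gives
$$\mathbb P\big(\sup_k|I_k|>r_0\big)\le\rho/r_0=\theta/8.$$
Let $N_k$ count the indices $0\le i<k$ with $X_i(y)\in Z$ and $|I_i|\le r_0$. The last two estimates give $\mathbb P(N_n\ge\theta n/2)\ge3\theta/8$.

By Lemma 4.4, $\lambda^{-N_k}|I_k|^{1/2}$ is a supermartingale. Markov's inequality yields
$$\mathbb P\big(N_n\ge\theta n/2,\ |I_n|>e^{-hn}\big)\le\sqrt\rho\,e^{-hn/2}.$$
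For large $n$ this is at most $\theta/8$, and the lemma follows. ∎

From now on, put $r=\rho/4$.

**Lemma 5.2.** *There are $p\in(0,1)$ and an integer $C$ with the following property. For every $n\ge n_0$ and every $x$, with probability at least $p$ there is $k$ such that*
$$k+n\le Cn^2\quad\text{and}\quad|X_{k,k+n}B(X_k(x),r)|\le e^{-hn}.$$

*Proof.* Take $y$ from Lemma 5.1, and put $y'=y+\rho/2\in B(x,3Rn)$. Let $\tau$ be the first time at which $|X_\tau(x)-x|\ge3Rn$. Up to that time, the walk stays within $4Rn$ of $x$.

Lemma 4.2 and optional stopping give $\sigma^2\mathbb E\tau\le(4Rn)^2$. Optional stopping also shows that the walk exits on each given side with probability at least $3/7$. By Markov's inequality, $\tau>112R^2n^2/\sigma^2$ has probability at most $1/7$. Steps have size at most $R$. Hence, with probability at least $2/7$, the walk comes within $R$ of $y'$ by time $112R^2n^2/\sigma^2$.

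Take $\ell$ from Lemma 4.3(b) for $\varepsilon=r$, and let $k$ be the first time that the walk is within $r$ of $y'$. Then
$$\mathbb P\big(k\le112R^2n^2/\sigma^2+\ell\big)\ge\tfrac27\Lambda^{-\ell}.$$
At time $k$ we have $B(X_k(x),r)\subset[y,y+\rho]$. The strong Markov property and Lemma 5.1 give the claim, with $p=\theta\Lambda^{-\ell}/14$. ∎

**Proposition 5.3.** *There is $\gamma>0$ such that the following holds for all large $m$, with $\eta=e^{-\gamma m^{1/3}}$. For every $x$, with probability at least $1-\eta$ there is $k\in\{0,\dots,m\}$ such that*
$$|X_{k,m}B(X_k(x),r)|\le\eta.$$

*Proof.* Put $n=\lfloor(m/C)^{1/3}\rfloor$. Let $j\ge n$ be the first time at which the interval
$$J=X_{j-n,j}B(X_{j-n}(x),r)$$
has length at most $e^{-hn}$. This is a stopping time. Apply Lemma 5.2, conditionally on the past, to $n$ consecutive blocks of $Cn^2$ steps. This gives $\mathbb P(j>m)\le(1-p)^n$.

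On the event $j\le m$, the expectation of $|X_{j,m}J|$ given the past at time $j$ is $|J|\le e^{-hn}$. So, outside an event of probability at most $(1-p)^n+e^{-hn/2}$, we have $j\le m$ and $|X_{j,m}J|\le e^{-hn/2}$. Take $k=j-n$, and choose $\gamma$ small enough. ∎

## 6. Proof of Theorem A

We show that, on a long interval, a random element is close to a step function with few steps. The steps of independent elements then avoid one another, which permits a finite ping-pong argument (compare [13]).

Let $m$ be large, let $\eta$ be as in Proposition 5.3, and put
$$\delta=\eta^{1/2},\qquad T=\eta^{-1/4}.$$
Let $a=X_m$. Independently choose $u$ uniformly in $[0,r)$, and put $\Gamma=u+r\mathbb Z$. Define the locally finite sets
$$D^-=\bigcup_{k=0}^mX_k^{-1}\Gamma,\qquad D^+=aD^-=\bigcup_{k=0}^mX_{k,m}\Gamma,\qquad D=D^-\cup D^+.$$
Averaging first over $u$ and then using (3), we get, for every Borel set $E$,
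$$\mathbb E\,\#(D\cap E)\le\frac{2(m+1)}r|E|. \tag{4}$$

**Lemma 6.1.** *With probability $1-O(\eta^{1/4})$, the following holds for all $x\in[-T,T]$ and both signs:*
$$\operatorname{dist}(x,D)>\delta\ \Longrightarrow\ \operatorname{dist}(a^{\pm1}(x),D)\le\delta. \tag{5}$$

*Proof.* Outside an event of probability at most $(2T/\delta+3)\eta=O(\eta^{1/4})$, the conclusion of Proposition 5.3 holds at every point of $\delta\mathbb Z\cap[-T-\delta,T+\delta]$. Assume that it does.

Let $x\in[-T,T]$ satisfy $\operatorname{dist}(x,D)>\delta$. The component $I$ of $\mathbb R\setminus D^-$ containing $x$ contains one of these grid points, say $x'$. For every $k\le m$, the interval $X_kI$ misses $\Gamma$, so it has length at most $r$. Thus $X_kI\subset B(X_k(x'),r)$ for every $k\le m$. Taking the $k$ supplied by Proposition 5.3 gives $|aI|\le\eta\le\delta$. The endpoints of $aI$ lie in $D^+$, which proves (5) for $a$.

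Replacing $(g_1,\dots,g_m)$ by $(g_m^{-1},\dots,g_1^{-1})$ preserves the distribution, replaces $a$ by $a^{-1}$, and interchanges $D^-$ and $D^+$. So the same estimate holds for $a^{-1}$. ∎

Take four independent copies $(a_i,D_i)$, $1\le i\le4$, of $(a,D)$. Let $U_i$ be the closed $\delta$-neighbourhood of $D_i$. Consider three conditions:

1. Property (5) holds for each $(a_i,D_i)$.
2. No $U_i$ contains $0$.
3. The sets $U_i\cap[-T,T]$ are pairwise disjoint.

The first fails with probability $O(\eta^{1/4})$. By (4), the second fails with probability $O(m\delta)$. If the third fails, then for some $i\ne j$ a point of $D_i\cap[-T-1,T+1]$ lies within $2\delta$ of a point of $D_j$. By independence and (4), the expected number of such pairs of points, for given $i,j$, is at most
$$\left(\frac{2(m+1)}r\right)^2(2T+2)\,4\delta=O(m^2\eta^{1/4}).$$
So all three conditions hold with probability $1-O(m^2\eta^{1/4})$. Assume that they do.

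Consider a product $s_N\cdots s_1$, where
$$s_j=a_{i_j}^{\pm1},\qquad i_j\ne i_{j+1},\qquad1\le N\le T/(Rm).$$
Put $x_0=0$ and $x_j=s_j(x_{j-1})$. Each $s_j$ moves points by at most $Rm$, so every $x_j$ lies in $[-T,T]$.

By condition 2, $x_0\notin U_{i_1}$. If $x_{j-1}\notin U_{i_j}$, then $x_j\in U_{i_j}$ by condition 1. If moreover $j<N$, then $x_j\notin U_{i_{j+1}}$ by condition 3. By induction $x_N\in U_{i_N}$, so $x_N\ne0$. Thus the product is nontrivial in $G$.

The elements $a_1a_2$ and $a_3a_4$ are independent, each with distribution $\mu^{*2m}$. A nonempty reduced word in them of length at most $T/(2Rm)$ expands to a product of the kind just considered. This proves the quantitative statement, for any positive $c<\gamma/4$.

In particular, a nontrivial finitely generated left-orderable group with finite abelianization satisfies no law. So in a left-orderable group with a law, every nontrivial finitely generated subgroup has infinite abelianization and maps onto $\mathbb Z$. ∎

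## 7. Proofs of Theorem B and Corollary C

*Proof of Theorem B.* Let $H$ be a subgroup generated by finitely many bounded Engel elements. We must show that $H$ is nilpotent.

Each $H/H^{(i)}$ is nilpotent by Gruenberg's theorem. By Proposition 3.1, there is $i$ such that $H/H^{(i)}$ and $H/H^{(i+1)}$ have the same Hirsch length. Hence $H^{(i)}$ has finite abelianization. It is finitely generated by Proposition 2.2. It is also left-orderable and satisfies a law, so Theorem A gives $H^{(i)}=1$. Thus $H$ is nilpotent. ∎

*Proof of Corollary C.* For (2), we may assume that $w$ is nontrivial in the free group. If $x$ is a new variable, then $x$ and $w$ freely generate a free group. So $[x,{}_nw]=1$ is a nontrivial law of $G$. Since $w(G)$ is generated by $n$-Engel elements, Theorem B shows that it is locally nilpotent.

For (1), take $w$ to be a single variable. Then $G$ is a torsion-free locally nilpotent $n$-Engel group. By Zelmanov's theorem [18] (see also [3]), such a group is nilpotent of class bounded in terms of $n$. ∎

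## References

1. R. Bastos, P. Shumyatsky, A. Tortora, M. Tota, *On groups admitting a word whose values are Engel*, Internat. J. Algebra Comput. 23 (2013); arXiv:1208.5623.
2. V. V. Bludov, A. M. W. Glass, V. M. Kopytov, N. Ya. Medvedev, *Unsolved problems in ordered and orderable groups*, arXiv:0906.2621.
3. R. G. Burns, Yu. Medvedev, *A note on Engel groups and local nilpotence*, J. Austral. Math. Soc. Ser. A 64 (1998).
4. B. Deroin, *Almost-periodic actions on the real line*, Enseign. Math. 59 (2013).
5. B. Deroin, V. Kleptsyn, A. Navas, K. Parwani, *Symmetric random walks on* $\mathrm{Homeo}^+(\mathbf R)$, Ann. Probab. 41 (2013), 2066–2089.
6. A. Fernández López, E. García, M. Gómez Lozano, *The Jordan algebras of a Lie algebra*, J. Algebra 308 (2007).
7. G. Havas, M. R. Vaughan-Lee, *4-Engel groups are locally nilpotent*, Internat. J. Algebra Comput. 15 (2005).
8. V. G. Kac, *Infinite Dimensional Lie Algebras*, 3rd ed., Cambridge University Press, 1990.
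9. Y. K. Kim, A. H. Rhemtulla, *On locally graded groups* and *Groups with ordered structures*, in Groups–Korea '94, de Gruyter, 1995.
10. P. Longobardi, M. Maj, *On some classes of orderable groups*, Rend. Sem. Mat. Fis. Milano 68 (1998).
11. P. Longobardi, M. Maj, A. H. Rhemtulla, *Groups with no free subsemigroups*, Trans. Amer. Math. Soc. 347 (1995).
12. D. Malicet, *Random walks on* $\mathrm{Homeo}(S^1)$, Comm. Math. Phys. 356 (2017).
13. A. Navas, *Groups, orders, and laws*, Groups Geom. Dyn. 8 (2014), 863–882.
14. D. J. S. Robinson, *A Course in the Theory of Groups*, 2nd ed., Springer, 1996.
15. P. Shumyatsky, A. Tortora, M. Tota, *On locally graded groups with a word whose values are Engel*, arXiv:1305.3045.
16. P. Shumyatsky, A. Tortora, M. Tota, *An Engel condition for orderable groups*, arXiv:1402.5247.
17. D. Witte Morris, *Amenable groups that act on the line*, Algebr. Geom. Topol. 6 (2006).
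18. E. Zelmanov, *On some problems of group theory and Lie algebras*, Math. USSR-Sb. 66 (1990).
19. E. Zelmanov, *Lie algebras and torsion groups with identity*, J. Comb. Algebra 1 (2017); arXiv:1604.05678.
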